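\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newcommand\R{\mathbb R}
\newcommand\D{\mathcal D}
\newcommand\PP{\mathcal P}
\newcommand\WW{\mathcal W}
\newcommand\OO{\mathcal O}
\newcommand\p{\partial}
\newcommand\ep{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf The Cauchy problem for the Ostrovsky equation with positive\\[.5ex]
dispersion: growth of Sobolev norms and the speed of the cascade}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} We study smooth solutions on the line of the Ostrovsky equation
\[
\p_x\Big(u_t-\beta\p_x^3u+\tfrac12\p_x(u^2)\Big)-\gamma u=0,\qquad \beta>0,\ \gamma>0 .
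\]
These solutions are global, and when $\gamma=0$ all their Sobolev norms are bounded. We prove that rotation destroys this boundedness, and we determine the speed of the resulting cascade. Every solution with data in $H^\infty(\R)$ satisfies $\|u(t)\|_{H^s}\le C\la t\ra^{s/4+\epsilon}$. For Baire generic data, $\limsup_{t\to\infty}t^{-(s-6)/4}\|u(t)\|_{H^s}=\infty$ for all $s\ge6$. Thus $1/4$ is the exact exponent of the frequency range that a generic solution reaches. Generic solutions of finite energy also grow like a power of time. The lower bound comes from a long chain of three-wave resonances. The upper bound comes from a bilinear estimate between long and short waves which remains valid for the nonlinear flow over very long times.

\section{Introduction}

The Ostrovsky equation
\begin{equation}\label{1.1}
u_t-\beta\p_x^3u+\tfrac12\p_x(u^2)-\gamma\p_x^{-1}u=0,\qquad u(0,x)=u_0(x),\quad x\in\R,
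\end{equation}
was derived in \cite{O} for long waves of small amplitude in a rotating fluid. The coefficient $\gamma>0$ comes from the Coriolis force, and $\gamma=0$ gives the Korteweg--de Vries (KdV) equation. The case $\beta<0$ is called negative dispersion. The case $\beta>0$, called positive dispersion, models capillary waves and magneto-acoustic waves.

The existence theory for \eqref{1.1} is well developed. Linares and Milan\'es \cite{LM} obtained global solutions in the energy space when $\beta>0$. Isaza and Mej\'{\i}a \cite{IM1,IM3} and Tsugawa \cite{Ts} proved local well-posedness in $H^s(\R)$ for $s>-3/4$. The endpoint $s=-3/4$ was reached by Li, Huang and Yan \cite{LHY} for $\beta<0$ and by Yan, Li, Huang and Duan \cite{YLHD} for $\beta>0$. Global well-posedness holds in $H^s(\R)$ for $s\ge0$, and somewhat below \cite{GL,IM2}. These works leave open how the global solutions behave. For KdV, the conservation laws \cite{MGK} bound every $H^k$ norm for all time. For \eqref{1.1} with $\beta>0$, the mass and the energy
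\[
\int u^2\,dx,\qquad \int\Big(\frac\beta2u_x^2+\frac\gamma2(\p_x^{-1}u)^2+\frac16u^3\Big)dx
\]
control at most one derivative.

Whether the higher norms of a Hamiltonian dispersive equation can be unbounded, and how fast they can grow, is a problem raised by Bourgain \cite{B1,B2}. Polynomial upper bounds are known for many equations; see \cite{B1,St,PTV}. Growth is harder to exhibit. Arbitrarily large finite growth was constructed in \cite{CKSTT} for the cubic Schr\"odinger equation on $\mathbb T^2$, and transfer of energy for water waves with vorticity in \cite{LMMT}. Unbounded solutions are known for the integrable Szeg\H o equations \cite{Po,GG,Th} and for the cubic Schr\"odinger equation on $\R\times\mathbb T^2$ \cite{HPTV}, and recent preprints \cite{C1,C2} construct infinite cascades on tori. We know of no earlier unbounded solution of \eqref{1.1}, and of no non-integrable equation of KdV type for which the optimal speed of the cascade has been found.

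In this paper we answer both questions for positive dispersion. By scaling we take $\beta=\gamma=1$ and write the equation as
\begin{equation}\label{1.2}
\D u+uu_x=0,\qquad \D=\p_t+i\omega(D),\qquad \omega(\xi)=\xi^3+\frac1\xi .
\end{equation}
Everything rests on the identity
\begin{equation}\label{1.3}
\omega(\lambda+\xi)-\omega(\lambda)-\omega(\xi)=3\lambda\xi(\lambda+\xi)-\frac{\lambda^2+\lambda\xi+\xi^2}{\lambda\xi(\lambda+\xi)} .
\end{equation}
For negative dispersion the two terms have the same sign, a fact used in \cite{LHY}. Here they cancel when $\lambda$ is large and $\xi\approx1/(\sqrt3\lambda)$. A long wave can therefore raise the frequency of a short wave from $\lambda$ to $\lambda+\xi$, and about $N^2$ such steps lead to frequency $N$. A long wave which completes one step in time $\tau$ carries mass about $1/\tau$. Conservation of mass then suggests $\tau\gtrsim N^2$, so that frequency $N$ is reached at time $N^4$. We show that this count is correct.

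We fix some notation. Solutions are real valued. We write $\|f\|$ for the $L^2(\R)$ norm, $\la f,g\ra=\int f\bar g$, $\|f\|_\WW=\|\hat f\|_{L^1}$ and $\la x\ra=(1+x^2)^{1/2}$. The spectrum of $f$ is the support of $\hat f$. The notation $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. A term $O_{L^p}(A)$ has $L^p_x$ norm $\lesssim A$, and $L^1_TL^p$ stands for $L^1([0,T];L^p(\R))$. Let $\chi_0$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $\mu$ we put
\[
u_{\le\mu}=P_{\le\mu}u=\chi_0(D/\mu)u,\qquad u_{>\mu}=u-u_{\le\mu},\qquad u_\mu=u_{\le\mu}-u_{\le\mu/2}.
\]
We use the Fr\'echet spaces
\[
H^\infty=\bigcap_sH^s(\R),\qquad X^\infty=\{f\in H^\infty:\ \p_x^{-1}f\in L^2\}.
\]
The second consists of the smooth data of finite energy.

Our main results are the following.

\begin{Theorem}\label{T1}
Let $\beta,\gamma>0$, let $k\ge14$ be an integer, and let $\|u_0\|_{H^k}\le R$. Then the solution of \eqref{1.1} satisfies
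\[
\|u(t)\|_{H^k}\le C(k,R,\beta,\gamma)\,\la t\ra^{\frac k4+2},\qquad t\in\R.
\]
In particular, if $u_0\in H^\infty$, then $\|u(t)\|_{H^s}\lesssim\la t\ra^{\frac s4+\epsilon}$ for all $s\ge0$ and $\epsilon>0$.
\end{Theorem}

\begin{Theorem}\label{T2}
Let $\beta,\gamma>0$.

{\rm(i)} For $u_0$ in a dense $G_\delta$ subset of $H^\infty$, the solution of \eqref{1.1} satisfies
\[
\limsup_{t\to\pm\infty}|t|^{-\frac{s-6}4}\|u(t)\|_{H^s}=\infty\qquad\text{for every }s\ge6 .
\]

{\rm(ii)} For $u_0$ in a dense $G_\delta$ subset of $X^\infty$, it satisfies
\[
\limsup_{t\to\pm\infty}|t|^{-\frac{s-9}6}\|u(t)\|_{H^s}=\infty\qquad\text{for every }s\ge9 .
\]
\end{Theorem}

\begin{Corollary}\label{C}
For $u_0\in H^\infty$ let $\nu(u_0)$ be the infimum of those $\nu>0$ for which $\|\hat u(t)\|_{L^2(|\xi|>t^\nu)}$ decays faster than every power of $t$ as $t\to+\infty$. Then $\nu(u_0)\le\frac14$ for every $u_0$, and $\nu(u_0)=\frac14$ on a dense $G_\delta$ set.
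\end{Corollary}

In particular, there are arbitrarily small smooth data of finite energy whose solutions are unbounded. Such solutions do not scatter in $H^9$, and no conserved quantity that is finite on $X^\infty$ can control this norm, however small $\gamma>0$ is.

Several of our tools are borrowed. We use normal forms \cite{Sh}, Kato's smoothing identity \cite{K}, and bilinear virial identities \cite{PV} with corrected densities, in the spirit of Ifrim and Tataru \cite{IT}. Resonances between long and short waves go back to Benney \cite{Be}, and chains of resonant triads appear in the kinetic theory of water waves \cite{DIP}. Each step of our chain is the $\pi$-pulse of two-level optics \cite{AE}. The passage from instability to generic growth by Baire's theorem follows Hani \cite{H} and G\'erard and Grellier \cite{GG}. The new ingredients are Lemma \ref{L3.1}, which treats frequency $\mu\ll1$ up to time $\mu^{-4}$, and Lemmas \ref{L5.1}--\ref{L5.3}, which control $N^2$ successive resonances without exponential loss.

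Section 2 collects preliminary facts. Section 3 contains the bilinear estimates, and Section 4 proves Theorem \ref{T1}. Section 5 constructs the chain of resonances, and Section 6 proves Theorem \ref{T2} and Corollary \ref{C}.

\medskip
\noindent{\bf Remark.} The exponents in Theorems \ref{T1} and \ref{T2}(i) differ by $3/2$, independently of $s$. We do not determine the exact exponent for a fixed $s$, and we prove no growth for $s<6$ or for Schwartz data. We do not claim that the slope $1/6$ in (ii) is optimal. Negative dispersion is not covered.

\section{Preliminaries}

In this section we recall two known results and prepare a normal form and a family of weights.

\begin{Lemma}[\cite{IM2}]\label{L2.1}
For $s\ge2$ and $u_0\in H^s$, equation \eqref{1.2} has a unique solution $u\in C(\R;H^s)$, and $\|u(t)\|=\|u_0\|$.
\end{Lemma}

Duhamel's formula shows that $X^\infty$ is invariant, and solutions in $X^\infty$ belong to $C^1(\R;H^\infty)$. If $v\in C([0,T];H^2)$ solves $\D v+vv_x=f$, the energy inequality for $u-v$ gives
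\begin{equation}\label{2.1}
\sup_{[0,T]}\|u-v\|\le\big(\|u_0-v(0)\|+\|f\|_{L^1_TL^2}\big)\exp\|v_x\|_{L^1_TL^\infty}.
\end{equation}

For a differential polynomial $\rho$ in $h$, we write $\rho'[f]=\sum_i\p_x^if\cdot\p\rho/\p h^{(i)}$. The next lemma states the KdV conservation laws, in the standard form in which the highest derivative in each monomial of the density occurs at least twice.

\begin{Lemma}[\cite{MGK,KMGZ}]\label{L2.2}
For each $j\ge1$ there are differential polynomials
\[
\rho_j=(\p_x^jh)^2+\tilde\rho_j,\qquad J_j=3(\p_x^{j+1}h)^2-\p_x^2\big((\p_x^jh)^2\big)+\tilde J_j
\]
such that $\rho_j'[h_{xxx}-hh_x]=-\p_xJ_j$. The monomials of $\tilde\rho_j$ and $\tilde J_j$ have degrees $m\ge3$. Those of $\tilde\rho_j$ have $2j+4-2m$ derivatives in total and at most $j-1$ on each factor. Those of $\tilde J_j$ have $2j+6-2m$ in total and at most $j+1$ on each factor.
\end{Lemma}

The quadratic part of $J_j$ comes from the identity
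\begin{equation}\label{2.2}
\p_t(f^2)=\p_x\big((\p_x^{-1}f)^2+(f^2)_{xx}-3f_x^2\big)+2f\,\D f .
\end{equation}

\begin{Lemma}\label{L2.3}
Let $\xi_1+\xi_2+\xi_3=0$, $0<|\xi_i|\le\frac12$, and $\Omega=\sum_i\omega(\xi_i)$. Then $|\Omega|^{-1}\le2\min_i|\xi_i|$.
\end{Lemma}

\begin{proof}
Let $\xi_+$ and $\xi_-$ be the largest and the smallest $|\xi_i|$. Then $\xi_1^2+\xi_1\xi_2+\xi_2^2\ge\frac34\xi_+^2$ and $|\xi_1\xi_2\xi_3|\le\xi_+^2\xi_-$. By \eqref{1.3}, $|\Omega|\ge\frac3{4\xi_-}-3\xi_+^2\xi_-\ge\frac1{2\xi_-}$.
\end{proof}

If $Q$ is a bilinear Fourier multiplier with symbol $q(\xi_1,\xi_2)$, let $B_Q$ be the multiplier with symbol $-iq/(\omega(\xi_1+\xi_2)-\omega(\xi_1)-\omega(\xi_2))$. Then
\begin{equation}\label{2.3}
\D B_Q(f,g)=Q(f,g)+B_Q(\D f,g)+B_Q(f,\D g).
\end{equation}

\begin{Lemma}\label{L2.4}
Let $u$ solve \eqref{1.2} with $u_0\in X^\infty$ and $\|u_0\|\le R$. Let $\nu\le\frac18$, and suppose that $|q|\lesssim\nu$ and that $q$ is supported in $|\xi_1|,|\xi_2|\le2\nu$. Then $B=B_Q(u,u)$ satisfies
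\[
\|B\|\lesssim\nu^{5/2},\qquad\|\p_x^jB\|_\infty\lesssim\nu^{3+j}\quad(j\ge-1),\qquad\|\D B-Q(u,u)\|\lesssim\nu^4,
\]
with constants depending on $R$.
\end{Lemma}

\begin{proof}
By Lemma \ref{L2.3}, the symbol of $B_Q$ is $O(\nu|\xi_1+\xi_2|)$. On $|\xi|\le2\nu$, the $L^1$ norms of $\hat u$ and $\widehat{\D u}=-\frac i2\xi\,\widehat{u^2}$ are $O(\nu^{1/2})$ and $O(\nu^2)$. Now use Young's inequality and \eqref{2.3}.
\end{proof}

Let $\kappa(x)=\int_{-1}^1\frac{1-\cos(x-y)}{(x-y)^2}\,dy$. Then $\kappa\sim\la x\ra^{-2}$, and $\kappa$ has spectrum in $[-1,1]$. We define
\[
[f]_\mu=\mu\kappa(\mu\,\cdot)*|f|^2 .
\]

\begin{Lemma}\label{L2.5}
{\rm(a)} We have $[f]_\mu\lesssim\mu\|f\|^2$, $\int[f]_\mu\lesssim\|f\|^2$, $|\p_x^j[f]_\mu|\lesssim\mu^j[f]_\mu$, and $[f]_\mu(x+y)\lesssim\la\mu y\ra^2[f]_\mu(x)$.

{\rm(b)} If $\chi\in C_c^\infty$, then $|\chi(D/\mu)f|^2+[\chi(D/\mu)f]_\mu\lesssim[f]_\mu$.

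{\rm(c)} If $h$ has spectrum in $|\xi|\ge\nu\ge\mu$, then $\int[f]_\mu|\p_x^{-1}h|^2\le C\nu^{-2}\int[f]_\mu|h|^2$, with $C$ absolute.
\end{Lemma}

\begin{proof}
We have $\kappa*\kappa\lesssim\kappa$. Also $\kappa=K*\kappa$ for a Schwartz function $K$, so $|\kappa^{(j)}|\lesssim\kappa$. Parts (a) and (b) follow, using the Cauchy--Schwarz inequality for (b). In (c), $\p_x^{-1}h$ is the convolution of $h$ with a kernel bounded by $C\la\nu y\ra^{-4}$. Apply the Cauchy--Schwarz inequality and the last bound in (a).
\end{proof}

\section{Bilinear estimates}

In this section $u$ is a solution with $u_0\in X^\infty$ and $\|u_0\|\le R$, and constants may depend on $R$. A function $d\ge0$ is \emph{slowly varying} if $d(t,x)\sim d(t,x')$ whenever $|x-x'|\le1$.

Long waves travel to the left and short waves to the right. Our first lemma turns the mass of the long waves into a weight which increases both in $x$ and, up to a small error, in $t$.

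\begin{Lemma}\label{L3.1}
There is $\mu_0=\mu_0(R)>0$ such that for each dyadic $\mu\le\mu_0$ there is a function $a(t,x)$ with the following properties.

{\rm(i)} $0\le a\lesssim1$, and $b:=a_x$ equals $[f]_\mu$ for some $f$ with $\|f\|\lesssim1$.

{\rm(ii)} $|\chi(D/\mu)u_x|\lesssim\mu(b^{1/2}+\mu^3)$ for every $\chi\in C_c^\infty((-1,1))$.

{\rm(iii)} $a_t=d+r$, where $d$ is slowly varying, $0\le d\lesssim\mu^{-1}$, and $\|r\|_{L^1_TL^\infty}\lesssim1+\mu^4T$ for all $T>0$.
\end{Lemma}

\begin{proof}
Let $\Lambda$ be a large dyadic absolute constant. Put
\[
\mu_1=4\Lambda\mu,\qquad w=u_{\le\Lambda\mu},\qquad h=u-w,\qquad l=u_{\le\Lambda\mu_1},\qquad g=u-l,
\]
\[
\mathcal B(\mu)^2=\mu^{-2}\int_0^T\!\!\int[u_{\le\mu}]_\mu\,u_{>\Lambda\mu}^2\,dx\,dt .
\]
We omit the subscript $\mu$ from the brackets.

\emph{Step 1: the weight.} We have $u^2=w^2+h(u+w)$. Lemma \ref{L2.4}, applied to $\frac12\p_xP_{\le\mu}(w^2)$, gives a function $p=u_{\le\mu}+B_1$ with spectrum in $|\xi|\le2\mu$ such that
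\[
\|\p_x^jB_1\|_\infty\lesssim\mu^{3+j},\qquad\D p=-\tfrac12\p_xP_{\le\mu}\big(h(u+w)\big)+O_{L^2}(\mu^4).
\]
Set $a=\mu^{-2}\int_{-\infty}^x[p_x]$. Then (i) and (ii) hold by Lemma \ref{L2.5}, and $b\le C[p]$ with $C$ absolute. By \eqref{2.2} with $f=p_x$, we have $a_t=d+r$, where
\[
d=\mu^{-2}\big([p]+\p_x^2[p_x]-3[p_{xx}]\big)=\mu^{-2}[p]\,(1+O(\mu^4)),
\]
\[
\|r\|_\infty\lesssim\mu^{-2}\|p_x\,\p_x\D p\|_{L^1}\lesssim\mu\int[p]^{1/2}|h|\,|u+w|+\mu^4 .
\]
Since $[p]\lesssim[u_{\le\mu}]+\mu^6$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{3.1}
\|r\|_{L^1_TL^\infty}\lesssim\mu^2T^{1/2}\mathcal B(\mu)+\mu^4T .
\end{equation}
It remains to prove $\mathcal B(\mu)\lesssim1+\mu^2T^{1/2}$.

\emph{Step 2: the remaining frequencies.} Using $h=(l-w)+g$ and $u^2=l^2+g(u+l)$, we write the equation for $h$ as
\[
\D h+hh_x+wh_x+\tfrac12w_xh=Q+G,
\]
\[
Q=-\tfrac12w_x(l-w)-\tfrac12\p_x\big(w^2-P_{\le\Lambda\mu}(l^2)\big),\qquad G=-\tfrac12w_xg+\tfrac12\p_xP_{\le\Lambda\mu}\big(g(u+l)\big).
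\]
Let $B_2$ be given by Lemma \ref{L2.4} for $Q$, and put $q=h-B_2$ and $\tilde w=w+B_2$. The terms $qB_{2,x}$, $B_2B_{2,x}$, $wB_{2,x}$ and $w_xB_2$ are $O_{L^2}(\mu^4)$. Hence
\[
\D q+qq_x+\tilde wq_x+\tfrac12\tilde w_xq=G+O_{L^2}(\mu^4),
\]
and \eqref{2.2} yields
\[
\frac d{dt}\int aq^2=\int(d+r-b_{xx})q^2+\int b\Big(3q_x^2-(\p_x^{-1}q)^2+\tfrac23q^3+\tilde wq^2\Big)+2\int aqG+O(\mu^4).
\]
Sobolev's inequality on unit intervals gives $\int b|q|^3\le\int bq_x^2+C(R)\int bq^2$. By Lemmas \ref{L2.4} and \ref{L2.5}(c),
\[
\int b(\p_x^{-1}q)^2\le C(\Lambda\mu)^{-2}\int[p]h^2+O(\mu^4),
\]
with $C$ absolute. We fix $\Lambda$ large and then $\mu_0$ small, so that these terms and those with $b_{xx}$ and $\tilde w$ are absorbed by $\int dq^2$. Replacing $q$ by $h$ and $p$ by $u_{\le\mu}$ in that integral costs $O(\mu^4)$. Thus, for some $c>0$,
\begin{equation}\label{3.2}
\frac d{dt}\int aq^2\ge c\mu^{-2}\int[u_{\le\mu}]h^2-C\|r\|_\infty-C\mu^4-2\Big|\int aqG\Big| .
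\end{equation}

The spectrum of $a$ lies in $[-\mu,\mu]$, so $P_{\le\Lambda\mu}(aq)=P_{\le\Lambda\mu}(aP_{\le\mu_1}q)$. Also $w=P_{\le\Lambda\mu}u_{\le\mu_1}$. By Lemma \ref{L2.5},
\[
|w_x|+|\p_xP_{\le\Lambda\mu}(aq)|\lesssim\mu[u_{\le\mu_1}]_{\mu_1}^{1/2}+\mu^4 .
\]
Since $g=u_{>\Lambda\mu_1}$, we get $\int_0^T|\int aqG|\,dt\lesssim\mu^2T^{1/2}\mathcal B(\mu_1)+\mu^4T$. Integrating \eqref{3.2} and using \eqref{3.1}, we obtain
\begin{equation}\label{3.3}
\mathcal B(\mu)^2\lesssim1+\mu^4T+\mu^2T^{1/2}\big(\mathcal B(\mu)+\mathcal B(4\Lambda\mu)\big),\qquad\mu\le\mu_0 .
\end{equation}

\emph{Step 3.} For $\mu>\mu_0$ we have $\mathcal B(\mu)^2\lesssim T/\mu\lesssim\mu^4T$. Fix $\mu_*>0$, and let $\bar{\mathcal B}<\infty$ be the supremum of $\mathcal B(\mu)/(1+\mu^2T^{1/2})$ over dyadic $\mu\ge\mu_*$. Then \eqref{3.3} gives $\bar{\mathcal B}^2\lesssim1+\bar{\mathcal B}$, uniformly in $\mu_*$. Hence $\bar{\mathcal B}\lesssim1$.
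\end{proof}

For the rest of this section we fix $k\ge14$ and a large dyadic $N$, and we assume
\begin{equation}\label{3.4}
T\le N^{4-20/k},\qquad\sup_{[0,T]}\|u(t)\|_{H^k}\le N^k .
\end{equation}
We now put $v=u_{\le1/N}$, $h=u-v$, $\phi=\p_x^{-1}h$ and $\psi=\p_x^{-2}h$. Then
\begin{equation}\label{3.5}
h_t=h_{xxx}-hh_x+\phi-(vh)_x+F,\qquad F=\tfrac12\p_x\big(P_{\le1/N}(u^2)-v^2\big).
\end{equation}
Bernstein's inequality gives
\[
\|\phi\|_\infty\lesssim N^{1/2},\quad\|\psi\|_\infty\lesssim N^{3/2},\quad\|\p_x^iv\|_\infty\lesssim N^{-i-1/2},\quad\|\p_x^iF\|_\infty\lesssim N^{-2},\quad\|\p_x^iF\|\lesssim1 .
\]

The \emph{order} of a monomial $\prod_{i=1}^m\p_x^{r_i}h$ with $m\ge2$ is $\sum r_i+\frac{m-2}2$. For $o\le2k$, the symbol $\PP_o$ denotes any linear combination of monomials of order at most $o$ with all $r_i\le k$. In $\PP_{2k+1/2}$ we allow $r_i\le k+1$. Let $I$ be a unit interval. Put the two highest factors in $L^2(I)$ and the others in $L^\infty(I)$. The Gagliardo--Nirenberg inequality and $\|h\|\lesssim1$ give
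\begin{equation}\label{3.6}
\|\PP_o\|_{L^1(I)}\lesssim\|h\|_{H^n(I)}^{o/n}\|h\|_{L^2(I)}^{2-o/n}
\end{equation}
for $n=k+1$, and also for $n=k$ if $o\le2k$. Summing over $I$, we find
\begin{equation}\label{3.7}
\|\PP_o\|_{L^1(\R)}\lesssim N^o,\qquad o\le2k .
\end{equation}

\begin{Lemma}\label{L3.2}
There is an identity $\p_t\mathcal R+\p_x\mathcal J=\mathcal S$ in which
\begin{align*}
\mathcal R&=(\p_x^kh)^2+\PP_{2k-3/2}+\psi\PP_{2k-4},\\
\mathcal J&=3(\p_x^{k+1}h)^2-\p_x^2\big((\p_x^kh)^2\big)+\textstyle\sum O_{L^\infty}(1)\PP_{2k+1/2}+\sum O_{L^\infty}(N^{3/2})\PP_{2k-2},\\
\mathcal S&=\phi\,\PP_{2k-7/2}+(\p_x^{-3}h)\PP_{2k-4}+\textstyle\sum_{i\ge1}(\p_x^iv)\PP_{2k}+O_{L^1}(N^{2k-4}),
\end{align*}
and all sums are finite.
\end{Lemma}

\begin{proof}
Let $j=k$ or $j=k-2$. By Lemma \ref{L2.2}, the cubic part of $\tilde\rho_j$ has order $2j-\frac32$ and the rest has order at most $2j-3$. Therefore
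\begin{align*}
\rho_j'[\phi]&=\p_x\big((\p_x^{j-1}h)^2\big)+e_j\phi(\p_x^{j-1}h)^2+Q_j+\phi\PP_{2j-7/2}+\PP_{2j-4},\\
\rho_j'[(vh)_x]&=\p_x(v\rho_j)+\textstyle\sum_{i\ge1}(\p_x^iv)\PP_{2j},\\
\rho_j'[F]&=2\p_x^jh\,\p_x^jF+\textstyle\sum_i(\p_x^iF)\PP_{2j-2}=O_{L^1}(N^{2j-4}).
\end{align*}
Here $e_j$ is a constant, and $Q_j$ is cubic, with $2j-3$ derivatives in total and at most $j-1$ on each factor. With $\hat J_j=J_j-(\p_x^{j-1}h)^2+v\rho_j$, equation \eqref{3.5} gives
\begin{equation}\label{3.8}
\p_t\rho_j+\p_x\hat J_j=S_j:=e_j\phi(\p_x^{j-1}h)^2+Q_j+\phi\PP_{2j-7/2}+\sum_{i\ge1}(\p_x^iv)\PP_{2j}+O_{L^1}(N^{2j-4}).
\end{equation}
In particular $\|S_{k-2}\|_{L^1}\lesssim N^{2k-11/2}$. We have to remove the first two terms of $S_k$.

The kernel of $\p_x^{-1}(1-P_{\le1/N})$ is bounded uniformly in $N$. So $\psi_t=h_x+\p_x^{-3}h+O_{L^\infty}(1)$. Next,
\[
\p_t(\psi\rho_{k-2})+\p_x(\psi\hat J_{k-2})=\psi_t\rho_{k-2}+\phi\hat J_{k-2}+\psi S_{k-2}.
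\]
The terms $\psi S_{k-2}$, $\phi v\rho_{k-2}$ and $h_x\tilde\rho_{k-2}$ are $O_{L^1}(N^{2k-4})$, and $\tilde J_{k-2}=\PP_{2k-7/2}$. For $f=(\p_x^{k-2}h)^2$ we have $h_xf-\phi f_{xx}=\p_x(hf-\phi f_x)$. Hence
\begin{multline}\label{3.9}
\p_t(\psi\rho_{k-2})+\p_x\big(\psi\hat J_{k-2}+\phi f_x-hf\big)\\
=3\phi(\p_x^{k-1}h)^2+\phi\PP_{2k-7/2}+(\p_x^{-3}h)\rho_{k-2}+O_{L^1}(N^{2k-4}).
\end{multline}

The symbol of $Q_k$ is a symmetric polynomial in $\xi_1,\xi_2,\xi_3$ of odd degree $2k-3$. Modulo $\xi_1+\xi_2+\xi_3$, it is a polynomial in the second and third elementary symmetric functions. As its degree is odd, it is divisible by $3\xi_1\xi_2\xi_3\equiv\xi_1^3+\xi_2^3+\xi_3^3$. Thus
\[
Q_k=C_1'[h_{xxx}]+\p_xC_2,
\]
where $C_1$ and $C_2$ are cubic, with $2k-6$ and $2k-4$ derivatives. After integration by parts we may assume that $C_1$ has at most $k-3$ derivatives on each factor, and then $C_2$ has at most $k-1$. By \eqref{3.5} and \eqref{3.7},
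\begin{equation}\label{3.10}
\p_tC_1+\p_xC_2=Q_k+O_{L^1}(N^{2k-4}).
\end{equation}
Subtract \eqref{3.10} and $e_k/3$ times \eqref{3.9} from \eqref{3.8} with $j=k$. This gives the lemma, with $\mathcal R=\rho_k-\frac{e_k}3\psi\rho_{k-2}-C_1$.
\end{proof}

Put $Y=1+N^{-2k}\|\mathcal S\|_{L^1_TL^1}$, which is finite.

\begin{Lemma}\label{L3.3}
Suppose that $|a|\lesssim1$ and $a_x=b=[f]_\mu$, with $\mu\le1$ and $\|f\|\lesssim1$. Suppose that $a_t=d+r$, where $d$ is slowly varying, $0\le d\lesssim N$, and $\|r\|_{L^1_TL^\infty}\le A$. Then for $2k-4\le o\le2k$,
\[
\int_0^T\!\!\int b^{1/2}|\PP_o|\,dx\,dt\lesssim N^{o+1-1/k}(Y+A)^{1/2}.
\]
\end{Lemma}

\begin{proof}
We have
\[
\frac d{dt}\int a\mathcal R=\int(d+r)\mathcal R+\int b\mathcal J+\int a\mathcal S,\qquad\|\mathcal R\|_{L^1}\lesssim N^{2k}.
\]
In the second term of $\mathcal J$ we move both derivatives onto $b$, and use $|b_{xx}|\lesssim b$. Then \eqref{3.6} and Young's inequality on each unit interval give
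\[
\int d\,\mathcal R\ge-CN^{k+1}\int d\,h^2,\qquad\int b\mathcal J\ge\int b(\p_x^{k+1}h)^2-CN^{k+1}\int bh^2 .
\]
Indeed, the worst terms are those with coefficient $N^{3/2}$, and they produce the factor $N^{3(k+1)/4}$. Since $N^{k+2}T\le N^{2k}$, integration in time yields
\[
\int_0^T\!\!\int b(\p_x^{k+1}h)^2\lesssim N^{2k}(Y+A).
\]
Also $\int_0^T\!\int bh^2\lesssim T\le N^4$. Let $\theta=o/(2k+2)$, so that $1-\theta\le3/k$. By \eqref{3.6} with $n=k+1$ and H\"older's inequality,
\[
\int_0^T\!\!\int b|\PP_o|\lesssim N^{2k\theta+4(1-\theta)}(Y+A)\le N^{o-2+18/k}(Y+A).
\]
On the other hand, $\int_0^T\!\int|\PP_o|\lesssim N^{o+4-20/k}$ by \eqref{3.4} and \eqref{3.7}. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}}

By \eqref{2.1} and density we may assume $u_0\in X^\infty$. By the symmetry $u(t,x)\mapsto u(-t,-x)$ we may assume $t>0$. Under \eqref{3.4}, we claim that
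\begin{equation}\label{4.1}
\|\mathcal S\|_{L^1_TL^1}\lesssim N^{2k-1/k}(\log N)\,Y^{1/2}.
\end{equation}

Let $1/N\le\mu\le\mu_0$. Apply Lemma \ref{L3.3} to the weight of Lemma \ref{L3.1}, with $A\lesssim(\mu N)^4$. For $\chi\in C_c^\infty((-1,1))$ and $2k-4\le o\le2k$, we get
\begin{equation}\label{4.2}
\int_0^T\!\!\int|\chi(D/\mu)u_x|\,|\PP_o|\lesssim\mu^3N^{o+3-1/k}Y^{1/2}+\mu^4TN^o\lesssim\mu^4N^{o+4-1/k}Y^{1/2}.
\end{equation}
We go through the terms of $\mathcal S$. The term $O_{L^1}(N^{2k-4})$ is acceptable by \eqref{3.4}.

\emph{The terms $(\p_x^iv)\PP_{2k}$.} These are covered by \eqref{4.2} with $\mu=4/N$.

\emph{The term $(\p_x^{-3}h)\PP_{2k-4}$.} Write $h=\sum_{\mu>1/N}u_\mu$. If $4\mu\le\mu_0$, then $\p_x^{-3}u_\mu=\mu^{-4}\chi(D/4\mu)u_x$ for a fixed $\chi$. By \eqref{4.2}, each such piece contributes $O(N^{2k-1/k}Y^{1/2})$. The sum of the other pieces is bounded in $L^\infty$ and contributes $O(TN^{2k-4})$.

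\emph{The term $\phi\PP_{2k-7/2}$.} Put $\phi_\mu=\p_x^{-1}u_\mu$. If $\mu\le N^{-1/4}$, then \eqref{4.2} bounds its contribution by
\[
C\mu^2N^{2k+1/2-1/k}Y^{1/2}\le CN^{2k-1/k}Y^{1/2}.
\]
If $N^{-1/4}<\mu\le N$, we use the simpler weight $a=\min(1,\mu)^3\int_{-\infty}^x[\phi_\mu]_1$. We have
\[
\D\phi_\mu=-\tfrac12(u^2)_\mu,\qquad\|\phi_\mu\|_\infty\lesssim\mu^{-1/2},\qquad\|\p_x^{-1}\phi_\mu\|_\infty\lesssim\mu^{-3/2}.
\]
So \eqref{2.2} gives $|a|+|a_t|\lesssim1$, and Lemma \ref{L3.3} applies with $d=0$ and $A\lesssim N^4$. By Lemma \ref{L2.5}(b),
\[
|\phi_\mu|\lesssim\max(\mu^{-3/2},\mu^{1/2})\,b^{1/2}\le N^{1/2}b^{1/2}.
\]
The contribution is again $O(N^{2k-1/k}Y^{1/2})$. Finally, $\|\p_x^{-1}u_{>N}\|_\infty\lesssim N^{-1/2}$, so this part contributes $O(TN^{2k-4})$. This proves \eqref{4.1}.

It follows from \eqref{4.1} that $Y\lesssim1$, and then that $\|\mathcal S\|_{L^1_TL^1}=o(N^{2k})$ as $N\to\infty$. Since $\int\mathcal R=\|\p_x^kh\|^2+O(N^{2k-3/2})$, Lemma \ref{L3.2} gives
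\[
\sup_{[0,T]}\|u\|_{H^k}^2\le CR^2+o(N^{2k})\le\tfrac14N^{2k}\qquad\text{for }N\ge N_0(k,R).
\]
By continuity, \eqref{3.4} therefore holds with $T=N^{4-20/k}$. Hence $\|u(t)\|_{H^k}\lesssim\la t\ra^{k^2/(4k-20)}$, and $k^2/(4k-20)\le k/4+2$ for $k\ge14$. The last assertion of the theorem follows by interpolating with the $L^2$ norm and taking $k$ large. \qed

\section{A chain of resonances}

Fix $4<\alpha\le7$, $0<\delta\le\frac1{10}\min(\alpha-4,1)$, and an integer $k\ge100/\delta$. Constants may depend on these numbers. For large $N$ put
\[
L=N^\alpha,\qquad W=N^\delta,\qquad\lambda_0=N^{1/k},\qquad\ep=W^{-4}L^{-3/2},\qquad\ep_1=W^2N^3L^{-3/2}.
\]
Note that $N^4/L\le W^{-10}$. A quantity is \emph{negligible} if it is $O(N^{-M})$ for every $M$.

\medskip
\noindent\emph{Frequencies.} By \eqref{1.3} we can define $\xi_j>0$ and $\lambda_{j+1}$ successively by
\begin{equation}\label{5.1}
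\lambda_{j+1}=\lambda_j+\xi_j,\qquad\omega(\lambda_{j+1})=\omega(\lambda_j)+\omega(\xi_j),\qquad\xi_j^{-2}=3\lambda_j^2+O(1).
\end{equation}
Let $n$ be the first index with $\lambda_n\ge N$. Since $\lambda_{j+1}^2-\lambda_j^2=2/\sqrt3+O(\lambda_j^{-2})$, the sum $\sum_{j<n}\lambda_j^p$ is $\sim N^{p+2}$ if $p>-2$, is $O(\log N)$ if $p=-2$, and is $O(1)$ if $p<-2$. The speeds
\[
c_j=\omega'(\lambda_j),\qquad v_j=-\omega'(\xi_j)
\]
both equal $3\lambda_j^2+O(1)$, and $c_{j+1}-c_j=6\lambda_j\xi_j(1+O(\lambda_j^{-2}))$.

\medskip
\noindent\emph{Lengths and times.} Define
\[
L_0=\frac{L\lambda_0}N,\qquad L_{j+1}=L_j\,\frac{c_{j+1}+v_j}{c_j+v_j},\qquad\ell_j=WL_j .
\]
Then $L_{j+1}/L_j=\lambda_{j+1}/\lambda_j+O(\lambda_j^{-4})$, so $L_j\sim L\lambda_j/N$. Let $t_0=0$, and let $I_j=[t_j,t_{j+1}]$ have length $20\ell_j/c_j$ and midpoint $t_j^*$. The final time is $T=t_n\sim WL$.

Put $t_{-1}^*=0$ and $t_n^*=T$. Let $x_*(t)$ be continuous, with $x_*(0)=0$ and slope $c_j$ on $[t_{j-1}^*,t_j^*]$, and let $x_j(t)$ be the affine function equal to $x_*$ on that interval. The short wave will follow $x_*$. The $j$th long wave will follow the line $Y_j$ and meet it at time $t_j^*$, where
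\[
Y_j(t)=x_*(t_j^*)-v_j(t-t_j^*),\qquad y_j=\frac{x-Y_j(t)}{L_j}.
\]

\medskip
\noindent\emph{Long waves.} Fix a real function $G$ with $\hat G\in C_c^\infty((-1,1))$ and $\int G=\pi/2$. Put
\[
g_j=\frac1{L_j}\sqrt{\frac{(c_j+v_j)(c_{j+1}+v_j)}{\lambda_j\lambda_{j+1}}}\sim g:=\frac NL,\qquad V_j^\circ=2g_jG(y_j)\cos\big(\xi_jx-\omega(\xi_j)t\big).
\]
Let $V_j$ solve $\D V_j=0$ with $V_j(t_j^*)=V_j^\circ(t_j^*)$. Explicitly,
\begin{equation}\label{5.2}
V_j=\frac{2g_j}{\sqrt{2\pi}}\operatorname{Re}\Big(e^{i(\xi_jx-\omega(\xi_j)t)}\int e^{i\theta y_j-i(t-t_j^*)\Phi_j(\theta)}\hat G(\theta)\,d\theta\Big),
\end{equation}
where $\Phi_j(\theta)=\omega(\xi_j+\theta/L_j)-\omega(\xi_j)+v_j\theta/L_j$. On $[-1,1]$, $\Phi_j$ and its derivatives are $O(\lambda_j^3L_j^{-2})$, and $T\lambda_j^3L_j^{-2}\lesssim WN^3/L\le1$. Hence, for every $M$,
\begin{equation}\label{5.3}
|V_j|+\xi_j^{-1}|\p_xV_j|\lesssim g\la y_j\ra^{-M}\ \text{ on }[0,T],\qquad\|V_j-V_j^\circ\|_{W^{1,\infty}}\lesssim gWN/L\ \text{ on }I_j .
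\end{equation}

For signs $\sigma_j=\pm1$, to be chosen, set $V=\sum_{j<n}\sigma_jV_j$. Its spectrum lies in $|\xi|\le1/\lambda_0$. On the spectrum of $V_j$ we have $\xi^{-2}=3\lambda_j^2+O(1)$, so these spectra have bounded overlap. Therefore
\begin{equation}\label{5.4}
\begin{gathered}
\|V\|_\WW\lesssim gN^2,\qquad\|V_x\|_\WW\lesssim gN,\qquad\|V_{xx}\|_\WW\lesssim g\log N,\\
\|\p_x^pV\|^2\lesssim N^{4-2p}/L\qquad(p=-1,0,1).
\end{gathered}
\end{equation}
Let $B=B_Q$ with $Q(f_1,f_2)=-\frac12\p_x(f_1f_2)$. Its symbol is
\begin{equation}\label{5.5}
\frac{\eta_1\eta_2(\eta_1+\eta_2)^2}{2\big(\eta_1^2+\eta_1\eta_2+\eta_2^2-3\eta_1^2\eta_2^2(\eta_1+\eta_2)^2\big)} .
\end{equation}
For small frequencies, the derivative $\p_{\eta_1}^p\p_{\eta_2}^q$ of \eqref{5.5} is $O(|\eta_1|^{1-p}|\eta_2|^{1-q})$. We define
\[
\tilde V=B(V,V),\qquad U=V+\tilde V,\qquad F=\D U+UU_x=\p_x(V\tilde V)+\tilde V\tilde V_x .
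\]

\begin{Lemma}\label{L5.1}
The signs can be chosen so that
\[
\sup_t\|\tilde V\|+\|F\|_{L^1_TL^2}\lesssim\ep_1,\qquad\|U\|_\WW\lesssim\frac{N^3}L,\qquad\|U_{xx}\|_\WW\lesssim\frac{N\log N}L .
\]
\end{Lemma}

\begin{proof}
By \eqref{5.4} and \eqref{5.5},
\[
\|\tilde V\|\lesssim\|V_x\|_\WW\|V_x\|\lesssim N^3L^{-3/2},\qquad\|\tilde V\|_\WW\lesssim g^2N^2\le g .
\]
This gives the bounds for $\tilde V$ and $U$, and also $T\|\tilde V\tilde V_x\|\lesssim\ep_1$. It remains to estimate
\[
\p_x(V\tilde V)=\sum_{i,j,l}\sigma_i\sigma_j\sigma_lF_{ijl},\qquad F_{ijl}=\p_x\big(V_l\,B(V_i,V_j)\big).
\]
Put $\chi_j=\la y_j\ra^{-2}$. Insert \eqref{5.2} and integrate by parts in the variables $\theta$. As $L_j\xi_j\ge1$, this gives
\[
|F_{ijl}|\lesssim g^3\xi_i\xi_j(\xi_i+\xi_j+\xi_l)\chi_i\chi_j\chi_l\lesssim g^3\sum(\xi_{i'}^2\chi_{i'})(\xi_{j'}\chi_{j'})\chi_{l'},
\]
where the last sum runs over the permutations $(i',j',l')$ of $(i,j,l)$.

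Take the signs independent and uniformly distributed. A product of six signs has mean zero unless its indices coincide in pairs. Applying the Cauchy--Schwarz inequality to each pair, we get
\[
\mathbb E\,|\p_x(V\tilde V)|^2\lesssim g^6\Big(\sum_i\xi_i^4\Big)\sum_{j,l}\xi_j^2\chi_j^2\chi_l^2 .
\]
Since $|v_j-v_l|\ge|j-l|-C$, we have
\[
\int_0^T\!\!\int\chi_j^2\chi_l^2\lesssim\min\Big(TL_j,\frac{L_jL_l}{|v_j-v_l|}\Big)\lesssim\frac{TL}{\la j-l\ra}.
\]
So the mean of $\|\p_x(V\tilde V)\|_{L^2([0,T]\times\R)}^2$ is $O(g^6TL\log^2N)$. For some choice of signs, therefore, $\|\p_x(V\tilde V)\|_{L^1_TL^2}\lesssim g^3TL^{1/2}\log N\lesssim\ep_1$.
\end{proof}

We fix these signs. Next we build an approximate solution of the adjoint linearized equation which climbs the chain. Fix a real $A\in C_c^\infty((-1,1))$ with $\|A\|=1$, and let
\[
Z_j(t,x)=(\lambda_j\ell_j)^{-1/2}A\Big(\frac{x-x_j(t)}{\ell_j}\Big)e^{i(\lambda_jx-\omega(\lambda_j)t)} .
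\]
Let $\Pi$ be the sharp projection onto $|\xi|\ge1$.

\begin{Lemma}\label{L5.2}
For $0\le j<n$ there are $\zeta_j\in C^1(I_j;H^\infty)$ with $\Pi\zeta_j=\zeta_j$, and constants $|\varkappa_j|=1$, such that:

{\rm(i)} $\|\zeta_j(t_j)-Z_j(t_j)\|$ and $\|\zeta_j(t_{j+1})-\varkappa_jZ_{j+1}(t_{j+1})\|$ are negligible;

{\rm(ii)} $\|\p_x\zeta_j\|_\infty\lesssim(N/WL)^{1/2}$;

{\rm(iii)} $\sum_j\int_{I_j}\|\D\zeta_j+V\p_x\zeta_j\|_{H^{1/2}}\,dt\to0$ as $N\to\infty$.
\end{Lemma}

\begin{proof}
Fix $j$ and write $\lambda,\xi,y$ for $\lambda_j,\xi_j,y_j$. Put
\[
\tau=L_j/\lambda^2,\qquad\eta=\lambda/\tau\sim N\lambda^2/L\lesssim W^{-1}.
\]
Then $|I_j|\sim W\tau$ and $g\lambda\sim1/\tau$. For $|m|\le4$ let
\[
\nu_m=\lambda+m\xi,\qquad\Theta_m=\nu_mx-(\omega(\lambda)+m\omega(\xi))t,\qquad\Delta_m=\omega(\nu_m)-\omega(\lambda)-m\omega(\xi).
\]
By \eqref{5.1}, $\Delta_0=\Delta_1=0$. The remainder formula for linear interpolation gives
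\[
\Delta_m=\tfrac12m(m-1)\xi^2\omega''(\lambda+O(\xi))=m(m-1)\lambda^{-1}(1+O(\lambda^{-2})).
\]
Let $q=\sigma_jg_jG(y)$, so that $\sigma_jV_j^\circ=2q\cos(\Theta_1-\Theta_0)$. We look for $z=\sum_mz_me^{i\Theta_m}$ such that the quantities
\[
E_m=(\p_t+\omega'(\nu_m)\p_x)z_m+i\Delta_mz_m+iq(\nu_{m-1}z_{m-1}+\nu_{m+1}z_{m+1})
\]
are small. We will take $\zeta_j=\Pi z$.

\emph{Step 1: the two resonant modes.} For $m=0,1$ put
\[
\mathcal N_m=(\lambda_{j+m}\ell_{j+m})^{-1/2},\qquad A_m=A\Big(\frac{x-x_{j+m}}{\ell_{j+m}}\Big),\qquad s_m=\frac{c_{j+m}+v_j}{L_j}.
\]
Then $(\p_t+\omega'(\nu_m)\p_x)A_m=0$ and $(\p_t+\omega'(\nu_m)\p_x)y=s_m$. The definitions of $L_{j+1}$ and $g_j$ give
\begin{equation}\label{5.6}
g_j\nu_1\mathcal N_1=s_0\mathcal N_0,\qquad g_j\nu_0\mathcal N_0=s_1\mathcal N_1,\qquad\frac{x-x_j}{\ell_j}-\frac{x-x_{j+1}}{\ell_{j+1}}=yL_j\Big(\frac1{\ell_j}-\frac1{\ell_{j+1}}\Big).
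\end{equation}
The coefficient of $y$ in the last expression is $O(W^{-1}\lambda^{-2})$. Define
\[
\vartheta(y)=\int_{-\infty}^yG,\qquad\varphi(y)=\frac{\lambda L_jg_j^2}{12}\int_{-\infty}^yG^2=O(\eta),
\]
\[
z_0=\mathcal N_0A_0e^{i\varphi}\cos\vartheta,\quad z_1=-i\sigma_j\mathcal N_1A_1e^{i\varphi}\sin\vartheta,\quad z_{-1}=-\frac{q\nu_0z_0}{\Delta_{-1}},\quad z_2=-\frac{q\nu_1z_1}{\Delta_2},
\]
and let the other $z_m$ be zero for now.

We write $f=\OO(\varrho)$ if, on $I_j$, $f$ is supported in $|x-x_*(t)|\le2\ell_j$ and
\[
|\p_t^a\p_x^bf|\lesssim\varrho\,\mathcal N_0\,\tau^{-a}L_j^{-b}\la y\ra^{-M}\qquad\text{for all }a,b,M.
\]
The functions $z_0,z_1$ obey these bounds with $\varrho=1$ and $M=0$. Hence $z_{-1},z_2=\OO(\eta)$. By \eqref{5.6},
\begin{align*}
E_0&=s_0\mathcal N_0e^{i\varphi}G\sin\vartheta\,(A_1-A_0)+i\Big(s_0\varphi'-\frac{\nu_{-1}\nu_0}{\Delta_{-1}}q^2\Big)z_0,\\
E_1&=i\sigma_js_1\mathcal N_1e^{i\varphi}G\cos\vartheta\,(A_0-A_1)+i\Big(s_1\varphi'-\frac{\nu_1\nu_2}{\Delta_2}q^2\Big)z_1 .
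\end{align*}
In each large parenthesis, both terms equal $\frac12\lambda^3q^2(1+O(\lambda^{-2}))$, and $\lambda^3g^2\sim\eta/\tau$. So $E_0,E_1=\OO(W^{-1}\lambda^{-2}\tau^{-1})$.

\emph{Step 2: the other modes.} For $m=-2,-1,2,3$ we have $E_m=\OO(\eta/\tau)$, and the remaining $E_m$ vanish. For these four values we add $iE_m/\Delta_m=\OO(\eta^2)$ to $z_m$. After this change,
\[
E_m=\OO\big((W^{-1}\lambda^{-2}+\eta^2)/\tau\big)\qquad\text{for all }m .
\]
If $f=\OO(\varrho/\tau)$, then $\|e^{i\Theta_m}f\|_{H^{1/2}}\lesssim\lambda^{1/2}\mathcal N_0L_j^{1/2}\varrho/\tau=W^{-1/2}\varrho/\tau$, and the integral of this over $I_j$ is $O(W^{1/2}\varrho)$. So the terms $E_me^{i\Theta_m}$ contribute to (iii) at most
\[
CW^{1/2}\sum_j\Big(W^{-1}\lambda_j^{-2}+\frac{N^2\lambda_j^4}{L^2}\Big)\lesssim W^{-1/2}\log N+W^{1/2}\Big(\frac{N^4}L\Big)^2\to0 .
\]

\emph{Step 3: the remaining errors.} The amplitudes $z_m$ vary on the scale $L_j\gtrsim N^3$. Hence $(1-\Pi)z$ and $(1-\Pi)z_t$ are negligible in every $H^s$. The symbol $\tilde\omega$ of $\Pi\omega(D)$ satisfies
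\[
|\tilde\omega(\nu+\theta)-\omega(\nu)-\omega'(\nu)\theta|\lesssim\nu\theta^2\la\theta\ra\qquad(\nu\ge2,\ \theta\in\R).
\]
Consequently, $\D\zeta_j+V\p_x\zeta_j-\sum E_me^{i\Theta_m}$ consists of negligible terms and of the following three.

(a) The Taylor remainder of $\tilde\omega$, together with $\sigma_jV_j^\circ\sum e^{i\Theta_m}\p_xz_m$. Their $H^{1/2}$ norms are $O(\lambda L_j^{-2})$. They contribute $O(\sum_jW/(\lambda_jL_j))=O(WNL^{-1}\log N)$.

(b) The term $\sigma_j(V_j-V_j^\circ)z_x$. By \eqref{5.3}, its norm is $O(g\lambda WN/L)$. It contributes $O(W^2N^3/L)$.

(c) The terms $\sigma_iV_iz_x$ with $i\ne j$. For $t\in I_j$ we have
\[
|Y_i(t)-x_*(t)|=v_i|t-t_i^*|+|x_*(t)-x_*(t_i^*)|,
\]
and the first summand is at least $9\ell_i$. If $i>j$, then $\ell_i\ge\ell_j$. If $i<j$, the second summand is at least $x_*(t_j)-x_*(t_{j-1}^*)\ge9\ell_j$. In both cases $|y_i|\ge W$ on the support of $z$. By \eqref{5.3}, these terms are negligible.

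This proves (iii). In the same way, on the support of $z$ we have $y\le-W$ at $t=t_j$ and $y\ge W$ at $t=t_{j+1}$. Since $\vartheta(-\infty)=0$ and $\vartheta(+\infty)=\pi/2$, part (i) follows with $\varkappa_j=-i\sigma_je^{i\varphi(+\infty)}$. Part (ii) holds because $\lambda\mathcal N_0\sim(N/WL)^{1/2}$.
\end{proof}

Now let $u$ be the solution of \eqref{1.2} with data
\begin{equation}\label{5.7}
u_0=U(0)+\ep\lambda_0\operatorname{Re}\Pi Z_0(0).
\end{equation}
By \eqref{5.5}, $\|\p_x^{-1}\tilde V\|\lesssim\|V_x\|_\WW\|V\|$. The second term of \eqref{5.7} has $H^k$ norm $O(\ep\lambda_0^{k+1/2})=O(N^{-4})$. Hence $u_0\in X^\infty$, and by \eqref{5.4},
\begin{equation}\label{5.8}
\|u_0\|_{H^k}^2\lesssim N^4/L,\qquad\|\p_x^{-1}u_0\|^2\lesssim N^6/L .
\end{equation}
Let $u^\sharp$ be the sharp projection of $u$ onto $|\xi|>\frac18$, and put $K=WT^{1/4}$.

The next lemma is a stability estimate. A direct use of \eqref{2.1} would lose an exponential factor. We use instead that a long wave conserves the $\dot H^{-1/2}$ norm of a short wave exactly.

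\begin{Lemma}\label{L5.3}
On $[0,T]$ we have
\[
\|u-V\|\lesssim\ep_1,\qquad\|u^\sharp\|_{H^{-1/2}}\lesssim\ep,\qquad\|u^\sharp\|\lesssim\ep K^{1/2}.
\]
\end{Lemma}

\begin{proof}
Let $p=k(3+6\delta)$, so that $\lambda_0^p=\ep_1/\ep$, and let $M=\la\lambda_0/8\ra^{2p}\sim(\ep_1/\ep)^2$. Define
\[
m(\xi)=\begin{cases}\la\lambda_0\xi\ra^{2p},&|\xi|\le\frac18,\\[2pt] M/(8|\xi|),&|\xi|\ge\frac18,\end{cases}\qquad\mu(\xi)=\xi m(\xi),\qquad\|f\|_m^2=\int m|\hat f|^2 .
\]
Then $\mu$ is odd, Lipschitz, and constant on $[\frac18,\infty)$. On the spectra of $U$ and $F$ we have $m\sim1$. The function $e=u-U$ satisfies
\[
\D e=-\p_x(He)-F,\qquad H=U+\tfrac12e,\qquad\|e(0)\|_m\lesssim M^{1/2}\ep\lesssim\ep_1 .
\]

We argue by continuity. Assume that $\|e\|_m\le C_1\ep_1$ on $[0,T']$, where $T'\le T$. Until the last step, constants may depend on $C_1$. Then $\|u^\sharp\|_{H^{-1/2}}\lesssim\ep$. By \eqref{5.8} and Theorem \ref{T1}, the part of $u$ with frequencies above $K$ has $H^1$ norm at most
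\[
CK^{1-k}T^{k/4+2}=CKT^2W^{-k}\le\ep .
\]
Hence
\begin{equation}\label{5.9}
\|u^\sharp\|\lesssim\ep K^{1/2}\le\ep_1,\qquad\|u^\sharp\|_\WW\lesssim\ep K .
\end{equation}
So it suffices to improve the assumed bound on $\|e\|_m$.

Write $\mu_i=\mu(\xi_i)$, and let $\Gamma$ be the plane $\xi_1+\xi_2+\xi_3=0$, with the measure normalized by Plancherel's theorem. Then
\begin{equation}\label{5.10}
\frac d{dt}\|e\|_m^2=i\int_\Gamma(\mu_1+\mu_2)\hat e(\xi_1)\hat e(\xi_2)\hat H(\xi_3)-2\operatorname{Re}\int m\hat F\bar{\hat e}.
\end{equation}
We split $\Gamma$ into $\Gamma_0=\{\max|\xi_i|\le\frac12\}$ and its complement $\Gamma_1$.

\emph{The region $\Gamma_1$.} The two largest frequencies exceed $\frac14$ in modulus and have opposite signs. Their values of $\mu$ therefore cancel. In the term containing $U$ they must be $\xi_1$ and $\xi_2$, so this term vanishes. In the term cubic in $e$ we symmetrize. The symbol becomes a multiple of $\mu_1+\mu_2+\mu_3$, which is the value of $\mu$ at the smallest frequency. By \eqref{5.9}, this term is at most
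\[
C\|\mu\hat e\|_{L^1}\|u^\sharp\|^2\lesssim(M^{1/2}\ep_1+M\ep K)\,\ep^2K\lesssim\ep_1^2\,\ep K^2 .
\]
Since $\ep K^2T\sim W^{-1/2}$, its time integral is $o(\ep_1^2)$.

\emph{The region $\Gamma_0$.} With $\Omega$ as in Lemma \ref{L2.3}, define
\[
\Psi(f_1,f_2,f_3)=\int_{\Gamma_0}\frac{\mu_1+\mu_2}\Omega\,\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3).
\]
The integral over $\Gamma_0$ in \eqref{5.10} equals
\begin{equation}\label{5.11}
-\frac d{dt}\Psi(e,e,H)+2\Psi(\D e,e,H)+\Psi(e,e,\D H).
\end{equation}
Let $\|f\|_*$ and $|f|_*$ be the $L^2$ and $L^1$ norms of $\la\lambda_0\xi\ra^p\hat f$ on $|\xi|\le\frac12$. Then $|f|_*\le\|f\|_*\lesssim\|f\|_m$. The two largest frequencies are comparable, so the mean value theorem gives $|\mu_1+\mu_2|\lesssim|\xi_3|\prod_i\la\lambda_0\xi_i\ra^p$. By Lemma \ref{L2.3},
\[
|\Psi(f_1,f_2,f_3)|\lesssim\|f_1\|_*\|f_2\|_*\,|\p_x^2f_3|_* .
\]

Put $a_0=N^3/L$ and $a_2=NL^{-1}\log N+\ep_1$. By Lemma \ref{L5.1},
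\[
|H_{xx}|_*\lesssim a_2,\qquad|\p_x^2(UU_x)|_*\lesssim a_0a_2,\qquad\|Ue\|_*\lesssim a_0\ep_1 .
\]
In $\|e^2\|_*$, either both input frequencies are at most $2$ in modulus, or both are at least $1$. Hence
\[
\|e^2\|_*\lesssim\|e\|_m^2+M^{1/2}\|u^\sharp\|^2\lesssim\ep_1(\ep_1+\ep K)\lesssim a_0\ep_1 .
\]
Thus $\|\D e\|_*\lesssim a_0\ep_1+\|F\|$. Also $\D H=-UU_x+F+\frac12\D e$. So the time integral of \eqref{5.11} is $O(\ep_1^2(a_2+Ta_0a_2))$. This is $o(\ep_1^2)$, because
\[
Ta_0a_2\lesssim W\log N\,\frac{N^4}L+W^3\Big(\frac{N^4}L\Big)^{3/2}\to0 .
\]

Integrating \eqref{5.10} and using Lemma \ref{L5.1} for its last term, we conclude that
\[
\|e(t)\|_m^2\le\big(C+CC_1+o(1)\big)\ep_1^2,
\]
with $C$ independent of $C_1$. For $C_1$ large and then $N$ large, this is at most $\frac12C_1^2\ep_1^2$. So the assumed bound holds on $[0,T]$. Finally, $u-V=e+\tilde V$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

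We first show that the solution constructed in Section 5 reaches frequency $N$.

\begin{Lemma}\label{L6.1}
For large $N$, the solution with data \eqref{5.7} satisfies, at the time $T\sim N^{\alpha+\delta}$,
\[
\|u(T)\|_{H^s}\gtrsim N^{s+\frac12-\frac32\alpha-4\delta}\qquad\text{for each }s\ge0 .
\]
\end{Lemma}

\begin{proof}
On $I_j$ we have $\frac d{dt}\la u,\zeta_j\ra=\la u,\D\zeta_j\ra+\frac12\la u^2,\p_x\zeta_j\ra$. The spectrum of $\zeta_j$ lies in $|\xi|\ge1$, and that of $(u-u^\sharp)^2$ lies in $|\xi|\le\frac14$. Therefore
\[
\frac d{dt}\la u,\zeta_j\ra=\big\la u^\sharp,\D\zeta_j+V\p_x\zeta_j\big\ra+\big\la u^\sharp\big(u-V-\tfrac12u^\sharp\big),\p_x\zeta_j\big\ra .
\]
Integrate over $I_j$ and sum over $j$. By Lemmas \ref{L5.2}(iii) and \ref{L5.3}, the first term contributes $o(\ep)$ in absolute value. By Lemmas \ref{L5.2}(ii) and \ref{L5.3}, the second contributes at most
\[
CT\,\ep K^{1/2}\,\ep_1\Big(\frac N{WL}\Big)^{1/2}\sim\ep\,W^{25/8}\Big(\frac{N^4}L\Big)^{7/8}=o(\ep).
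\]
By Lemma \ref{L5.2}(i), it follows that
\[
|\la u(T),Z_n(T)\ra|\ge|\la u_0,Z_0(0)\ra|-o(\ep).
\]
Since $\|Z_0\|^2=1/\lambda_0$, the pairing on the right equals $\ep/2$ up to a negligible error. Finally, $\|Z_n\|_{H^{-s}}\lesssim N^{-s-1/2}$. Thus $\|u(T)\|_{H^s}\gtrsim\ep N^{s+1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In case (i) let $\mathcal X=H^\infty$, $\alpha_0=4$ and $s_0=6$. In case (ii) let $\mathcal X=X^\infty$, $\alpha_0=6$ and $s_0=9$. In both cases $\frac32\alpha_0-\frac12=s_0-\frac12$. For rational $s\ge s_0-\frac14$ and an integer $i\ge1$, put $\theta=(s-s_0+\frac14)/\alpha_0$ and
\[
\mathcal G_{s,i}=\{u_0\in\mathcal X:\ \|u(t)\|_{H^s}>i\,t^\theta\ \text{for some }t>i\}.
\]
By \eqref{2.1}, the map $u_0\mapsto u(t)$ is continuous from $\mathcal X$ to $L^2$. The $H^s$ norm is lower semicontinuous on $L^2$. Hence $\mathcal G_{s,i}$ is open.

We show that it is dense. Choose $\alpha>\alpha_0$ close to $\alpha_0$, and $\delta$ small, so that
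\[
s+\tfrac12-\tfrac32\alpha-4\delta>\theta(\alpha+\delta).
\]
The integer $k$ in Section 5 can be as large as we like. So \eqref{5.8} and Lemma \ref{L6.1} provide, in any given seminorm ball about $0$ in $\mathcal X$, data $w_0$ whose solution $w$ satisfies $\|w(T)\|_{H^s}>iT^\theta$ for some $T>i$.

Let $u_0\in\mathcal X$ be arbitrary, with solution $u$. Let $u^y$ be the solution with data $u_0+w_0(\cdot-y)$. The seminorms of $\mathcal X$ are translation invariant, so these data are close to $u_0$ for every $y$. The sum $u+w(\cdot-y)$ solves \eqref{1.2} up to the error $\p_x(u\,w(\cdot-y))$, which tends to $0$ in $L^1_TL^2$ as $y\to\infty$. By \eqref{2.1},
\[
\|u^y(T)-u(T)-w(T,\cdot-y)\|\to0 .
\]
Hence $u^y(T,\cdot+y)$ converges weakly in $L^2$ to $w(T)$, and $\liminf_{y\to\infty}\|u^y(T)\|_{H^s}\ge\|w(T)\|_{H^s}$. So $u_0+w_0(\cdot-y)\in\mathcal G_{s,i}$ for large $y$.

By Baire's theorem, $\bigcap_{s,i}\mathcal G_{s,i}$ is a dense $G_\delta$ set. Every real $s\ge s_0$ has a rational number in $[s-\frac14,s]$, so the assertion for $t\to+\infty$ holds on this set. Intersecting it with its image under $x\mapsto-x$ gives both directions of time.
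\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By Theorem \ref{T1}, $\|\hat u(t)\|_{L^2(|\xi|>t^\nu)}\lesssim t^{2-k(\nu-1/4)}$ for every $k\ge14$. Hence $\nu(u_0)\le\frac14$. Suppose that this quantity decays faster than every power for some $0<\nu<\frac14$. Interpolating with Theorem \ref{T1}, we see that the part of $u(t)$ with frequencies above $t^\nu$ is bounded in every $H^s$. Conservation of mass then gives $\|u(t)\|_{H^s}\lesssim t^{\nu s}$ for $t\ge1$. For large $s$ this is impossible on the set of Theorem \ref{T2}(i).
\end{proof}

\end{document}
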